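\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks]{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{pb}[lemma]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Hq}{\mathbb H}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Rc}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Sc}{\mathrm{Sc}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Lie}{\mathcal L}
\newcommand{\LL}{\mathbf L}
\newcommand{\XX}{\mathsf X}
\newcommand{\YY}{\mathsf Y}
\newcommand{\cB}{\mathcal B}
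\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\hn}{\hat\nabla}
\newcommand{\la}{\lessapprox}
\newcommand{\dt}{\partial_\tau}

\title[Non-uniqueness of Ricci flows with positive Ricci curvature]{On the non-uniqueness of Ricci flows with positive Ricci curvature coming out of metric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider complete Ricci flows $(M^n,g(t))_{t\in(0,T]}$ with $\Rc\geq-1$ and $|\Rm|\leq c/t$. Every such flow comes out of a metric space. We show that in all sufficiently large dimensions this space does not determine the flow: uncountably many pairwise non-isometric flows on $\R^n$ with $\Rc>0$ and $|\Rm|\leq c/t$ come out of one metric cone. They arise from a linearly unstable expanding gradient soliton with positive Ricci curvature. The main step is the construction of an unstable, asymptotically conical, Ricci-flat metric on $\R^n$ which is uniformly expanded by a harmonic vector field.
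\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
Let $(M^n,g(t))_{t\in(0,T]}$ be a complete Ricci flow with
\begin{equation}\label{class}
|\Rm(\cdot,t)|\leq\frac{c_0}{t},\qquad \Rc(\cdot,t)\geq-1 .
\end{equation}
By \cite[Lemma 3.1]{SiTo}, the distances $d(g(t))$ converge locally uniformly to a metric $d_0$ on $M$ as $t\searrow0$. The flow is said to \emph{come out of} any metric space isometric to $(M,d_0)$. Deruelle, Schulze and Simon \cite{DSS} proved that the flow is smooth up to time zero wherever $d_0$ is smooth. Our subject is what $d_0$ determines when it has singular points.

\begin{pb}\label{pb}
Suppose that two complete Ricci flows satisfy \eqref{class} and come out of the same metric space. Must they be isometric?
\end{pb}

A positive answer would make Ricci flow a canonical smoothing of every space to which it applies with the bounds \eqref{class}. We show that the answer is no in large dimensions.

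The model solutions are the expanding gradient solitons, which we normalise by
\[
\Rc(g)+\tfrac12g=\Hess F .
\]
Such a soliton is \emph{unstable} if $L_F=\Delta+\nabla_{\nabla F}+2\Rm$ has a positive eigenvalue on symmetric $2$-tensors in $L^2(e^F)$. By scaling, a soliton which satisfies \eqref{class} has $\Rc\geq0$. Then $F$ is uniformly convex, $M$ is diffeomorphic to $\R^n$, and there are no closed minimal submanifolds of positive dimension. This is the difficulty in Problem \ref{pb}: it rules out the usual source of non-uniqueness, a small minimal sphere at the tip.

\subsection{Main results}

\begin{thm}\label{main}
For every sufficiently large $n$ there are a metric cone $X$, a constant $c_0$, and uncountably many complete Ricci flows $(\R^n,g(t))_{t\in(0,1]}$ coming out of $X$, with
\[
\Rc(g(t))>0,\qquad|\Rm(g(t))|\leq c_0/t,\qquad \operatorname{inj}(g(t))\geq\sqrt{t/c_0},
\]
no two of which are isometric on any time interval $(0,T)$. One of them is an expanding gradient soliton. If $n$ is divisible by $4$, then $X$ is the cone over a smooth metric on $S^{n-1}$.
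\end{thm}

\begin{thm}\label{soliton}
For every sufficiently large $n$ divisible by $4$, there is an unstable, asymptotically conical, expanding gradient soliton on $\R^n$ with positive Ricci curvature.
\end{thm}

The instability is located in a Ricci-flat region at the tip of the soliton. Let $n=4m+4$, and let $\cG=\Sp(1)\times\Sp(1)\times\Sp(m)$ act on $\R^n=\Hq\times\Hq^m$ by $(x,z)\mapsto(p'xp^{-1},p'zA^{-1})$.

\begin{thm}\label{flat}
For every sufficiently large $m$ there are a complete $\cG$-invariant Ricci-flat metric $g$ on $\R^{4m+4}$ and an invariant vector field $\xi$ with the following properties.
\begin{itemize}
\item[(i)] $\Delta\xi=0$ and $\frac12\Lie_\xi g\geq c\,g$ for some $c>0$.
\item[(ii)] In suitable coordinates at infinity, $\xi=r\partial_r$ and $g=dr^2+r^2\gamma+O(r^{-3/2})$ with derivatives, where $\gamma$ is an invariant Einstein metric on $S^{n-1}$.
\item[(iii)] Every invariant solution of $\Delta h+2\Rm(h)=0$ with $h=O(r^{2-n+\beta})$, $\beta<3/2$, vanishes.
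\item[(iv)] $\int|\nabla h|^2-2\Rm(h,h)<0$ for some compactly supported invariant $h$.
\end{itemize}
\end{thm}

\subsection{Related results}
Lee \cite{Lee} proved uniqueness under $|\Rm|\leq c_0/t$ for smooth initial data, and Deruelle \cite{Der} proved uniqueness of expanding solitons with non-negative curvature operator asymptotic to a given smooth cone. Flower \cite{Flower} treated Reifenberg initial spaces under a lower sectional curvature bound. Flower, Lee and Schulze \cite[Theorem 1.1]{FLS} showed that the answer to Problem \ref{pb} is yes if both flows have non-negative sectional curvature. By Theorem \ref{main}, sectional curvature cannot be replaced by Ricci curvature in their theorem.

Angenent and Knopf \cite{AK} found cones with many expanding solitons. These live on $\R^{p+1}\times S^q$, so they do not satisfy \eqref{class}. Deruelle, Ozuch and Schulze \cite{DOS} showed that an unstable asymptotically conical soliton gives rise to further flows out of its cone. They record that solitons with non-negative sectional curvature, weakly PIC1 solitons and K\"ahler solitons are stable, and that they know of no unstable example with positive scalar curvature. Section \ref{flows} uses their mechanism; we include a short proof because we have to keep track of the Ricci curvature.

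Our construction uses several known ideas. Perelman \cite[\S6]{Per} observed that a backward Ricci flow yields an almost Ricci-flat metric after adding a large number of dimensions. Quotients by diagonal actions go back to Cheeger \cite{Ch}. The approximate shrinking soliton \eqref{ghat} is modelled on the shrinking solitons of \cite{AK}. Asymptotically conical Ricci-flat metrics of cohomogeneity one on $\R^{4m+4}$ appear in \cite{Chi}; ours have cohomogeneity two.

\subsection{Outline of paper}
B\"ohm's Ricci-flat manifold $B=\R^4\times S^3$ is unstable, and has a convex function of constant Laplacian whose Hessian degenerates along the core $\{0\}\times S^3$. Section \ref{bohm} collects what we need about it. The quotient $(B\times\Hq^m)/\Sp(1)$ is a Euclidean space, in which the core has become a family of Hopf fibres shrinking to the origin. Section \ref{quot} writes the equation $\Rc=0$ on the quotient as an equation on $B\times\Hq^m$.

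For large $N=4m$, the product metric almost solves this equation, and $\tau=|z|^2/2N$, $z\in\Hq^m$, behaves like backward time. We let the core have radius $\ep\sqrt{1+\tau}$, so that the metric is conical at infinity. We take $\ep$ slightly smaller than $N^{-1/2}$, so that the instability of $B$ survives the volume growth of $\Hq^m$. We also excite the unstable modes of $B$, with the sign which makes the core grow with $\tau$. Sections \ref{linear} and \ref{exist} correct this to a Ricci-flat metric, with an error smaller than the excited modes. Section \ref{convex} constructs $\xi$ and completes the proof of Theorem \ref{flat}.

In Section \ref{expander} we glue the result into the tip of a conically singular Bryant soliton. Property (i) gives positive Ricci curvature. Theorem \ref{main} is proved in Section \ref{flows}.

\subsection{An open problem}
The proof gives no useful bound on the dimension.
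\begin{pb}
What is the least dimension in which the answer to Problem \ref{pb} is no? Is it four?
\end{pb}

\subsection{Notation}
\begin{itemize}
\item[(1)] $\Delta=-\nabla^*\nabla$ and $L=\Delta+2\Rm$, with the convention $\Rm(g)=\Rc$. A \emph{Jacobi field} is a solution of $Lh=0$. TT means trace-free and divergence-free. $\Sc$ is the scalar curvature.
\item[(2)] $\chi$ is a smooth non-increasing function, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.
\item[(3)] In Sections \ref{quot}--\ref{convex}, the constants $c$, $C$ and those implicit in $\lesssim$ and $\asymp$ are independent of $N$, and $o(1)$ refers to $N\to\infty$. We write $A\la B$ if $A\leq N^{o(1)}B$.
\end{itemize}

\section{The Lichnerowicz operator of B\"ohm's metric}\label{bohm}

B\"ohm \cite{Bohm} constructed on $B=\Hq\times S^3$ a complete Ricci-flat metric
\[
g_B=ds^2+a_1^2\gamma_1+a_2^2\gamma_2,\qquad a_1(0)=0,\quad a_2(0)=1,
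\]
asymptotic to the cone $g_C=dr^2+\frac25r^2(\gamma_1+\gamma_2)$. Here $\gamma_1,\gamma_2$ are unit round metrics on $S^3$. With $v=a_1^3a_2^3$ the equations are
\begin{equation}\label{ode}
(va_i'/a_i)'=2v/a_i^2,\qquad a_1''/a_1+a_2''/a_2=0 .
\end{equation}
Modulo scaling this is a planar autonomous system. The cone is a focus, whose exponents are the roots $\zeta=\frac12(-5+i\sqrt{15})$ and $\bar\zeta$ of $\zeta^2+5\zeta+10=0$.

Let $u=u(s)$ solve $\Delta u=7$, $u(0)=0$. Put $Z=\nabla u$, let $\varphi_t$ be its flow, and define the function $r$ on $B$ by $Zr=r$ and $r/s\to1$ at infinity. Linearising at the focus gives $c_B\in\mathbb C\setminus\{0\}$ with
\begin{equation}\label{asym}
g_B=g_C+\re(c_Br^\zeta)\,e+O(r^{-5}),\qquad u=\tfrac12r^2+\mathrm{const}+O(r^{-3}),
\end{equation}
with derivatives, where $e=\frac25r^2(\gamma_1-\gamma_2)$.

Let $\Sp(1)^3$ act on $B$ by simultaneous left multiplication and by right multiplication on each factor. An invariant symmetric $2$-tensor is the sum of a \emph{diagonal} tensor $\alpha\,ds^2+\beta_1a_1^2\gamma_1+\beta_2a_2^2\gamma_2$ and a multiple of $e_\times=a_1a_2\sum_a\sigma^1_a\odot\sigma^2_a$, where the $\sigma^i_a$ are the right-invariant coframes. The operator $L$ preserves this splitting, and
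\begin{equation}\label{cross}
L(fe_\times)=\Big(\Delta f-\Big(\frac2{a_1^2}+\frac2{a_2^2}+\Big(\frac{a_1'}{a_1}-\frac{a_2'}{a_2}\Big)^2\Big)f\Big)e_\times .
\end{equation}
On the cone, $L$ acts on the coefficients of $g_C$, $7dr^2-g_C$, $e_\times$ and $e$ by
\begin{equation}\label{conemodes}
\partial_r^2+6r^{-1}\partial_r+\mu r^{-2},\qquad\mu=0,\ -14,\ -10,\ 10\ \text{ respectively.}
\end{equation}

\begin{lemma}\label{lemB}
{\rm(i)} $\Hess u\geq c\,(ds^2+a_1^2\gamma_1+\min(1,s^2)a_2^2\gamma_2)$. The tensor $J=g_B-\Hess u$ is a TT Jacobi field, and $J=-\frac12\re(\zeta c_Br^\zeta)e+O(r^{-5})$.

{\rm(ii)} For $0<\delta<\frac12$ and compactly supported invariant $h$,
\[
\|(1+r)^{\delta-1}h\|_{L^2}\leq C_\delta\|(1+r)^{\delta+1}Lh\|_{L^2}.
\]

{\rm(iii)} There are $\Lambda_1>\Lambda_2>\dots>0$ with $2\leq\Lambda_j/\Lambda_{j+1}\leq C$, and diagonal tensors $\psi_j$ with $\beta_2=1$ on the core, such that
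\[
L\psi_j=\Lambda_j\psi_j,\qquad|\nabla^i\psi_j|\leq C_i(1+r)^{-5/2-i}e^{-c\sqrt{\Lambda_j}\,r}.
\]
\end{lemma}

\begin{proof}
(i) By \eqref{ode}, $a_i'>0$ for $s>0$ and $a_2''(0)>0$. Also $u'>0$ for $s>0$, $u''(0)=7/4$, and $(vu'')'=3vu'\sum(a_i'/a_i)^2\geq0$. The eigenvalues of $\Hess u$ are $u''$ and $u'a_i'/a_i$, and they tend to $1$ at infinity. This gives the lower bound. The statements on $J$ follow from $\Rc=0$, $\Delta u=7$ and \eqref{asym}.

(ii) We first note that a diagonal TT solution of $L\psi=\Lambda\psi$ is determined by the value of $\beta_2$ on the core. If this value is zero, then $\psi$ vanishes on the core, because it is trace-free. Its lowest non-zero Taylor term would be an $SO(4)$-invariant harmonic polynomial tensor of positive degree on $\R^4$, hence a multiple of $x\otimes x-\frac14|x|^2$. That tensor is not divergence-free, so $\psi=0$ by analyticity.

A decaying invariant Jacobi field has harmonic trace and divergence, so it is TT by the maximum principle. It is diagonal by \eqref{cross}, and therefore a multiple of $J$. Since $(1+r)^{\delta-1}J\notin L^2$, and $-\frac52-\delta$ is not the real part of an indicial root of \eqref{conemodes}, the estimate follows from the Fredholm theory of \cite{LM}.

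(iii) The exponentially decaying solution of $f''+6f'/r+10f/r^2=f$ has the form $\re(c'r^\zeta)+O(r^{-1/2})$ near $0$, with $c'\neq0$. For $\Lambda$ in a geometric sequence of ratio $e^{-4\pi/\sqrt{15}}$, a real multiple $f_\Lambda$ of $f(\sqrt\Lambda r)$ has leading term $-\frac12\re(\zeta c_Br^\zeta)$. Then
\[
\psi=J+(1-\chi(r))\big(f_\Lambda+\tfrac12\re(\zeta c_Br^\zeta)\big)e
\]
satisfies $|(L-\Lambda)\psi|\lesssim\Lambda(1+r)^{-5}$ and $\|\psi\|_{L^2}\asymp\Lambda^{-1/2}$. The positive spectrum of $L$ is discrete, so $L$ has an eigenvalue $\Lambda+O(\Lambda^{3/2})$. Its eigentensor is diagonal and TT, and we normalise $\beta_2=1$ on the core. By the uniqueness statement above and compactness, these tensors are uniformly bounded on $\{r\leq2\}$.

For $r\geq1$ and $\beta=\beta_1-\beta_2$, the divergence and eigenvalue equations read
\[
r\alpha'+7\alpha=O(r^{-5/2})|\mathbf y|,\qquad r^2\beta''+6r\beta'+10\beta=O(r^{-5/2}+\Lambda r^2)|\mathbf y|,
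\]
where $\mathbf y=(\alpha,\beta,r\beta')$. Gronwall's inequality gives $|\mathbf y|\lesssim r^{-5/2}$ for $r\leq C\Lambda^{-1/2}$. Beyond this radius the norm of the eigentensor is a subsolution of $\Delta-\Lambda/2$, which gives the exponential decay. Elliptic estimates bound the derivatives.
\end{proof}

\section{The Ricci curvature of an $\Sp(1)$ quotient}\label{quot}

Let $N=4m$, and let $\Sp(1)$ act on $B\times\Hq^m$ by left multiplication on all three factors. The action is free, and the slice $\Hq\times\{1\}\times\Hq^m$ identifies the quotient $M$ with $\R^{N+4}$. The right multiplications induce the action of $\cG$.

We write $z$ for both the coordinate and the Euler field of $\Hq^m$, and put
\[
\tau=|z|^2/2N,\qquad\theta=\langle z,dz\rangle=N\,d\tau .
\]
A tensor on $B\times\Hq^m$ is \emph{admissible} if it is invariant under $\Sp(1)^3\times O(N)$. Admissible symmetric $2$-tensors and vector fields have the form
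\begin{equation}\label{coef}
h=h_0+N^{-1}\bar h\,|dz|^2+2h_1\odot\theta+h_2\,\theta^2,\qquad Y=Y_0+Y_1z,
\end{equation}
where the \emph{coefficients} are invariant tensors on $B$ depending on $\tau$. We give $h_\ell$ and $Y_\ell$ \emph{degree} $\ell$, and $\bar h$ degree $0$. An admissible metric $G$ induces a $\cG$-invariant metric $g$ on $M$. Admissible vector fields are horizontal. Over the principal orbits, restriction to horizontal vectors identifies admissible symmetric $2$-tensors with $\cG$-invariant ones: it is injective, and both kinds have seven components.

Let $K_1,K_2,K_3$ generate the action. By invariance $G(K_a,K_b)=k\,\delta_{ab}$ for a function $k>0$. If $A$ is the coefficient of $|dz|^2$ in $G$, then
\[
K_a^\flat=\kappa_a+A\vartheta_a,\qquad\vartheta_a=\langle i_az,dz\rangle,
\]
where $\kappa_a$ is a $1$-form on $B$ depending on $\tau$, and $i_1,i_2,i_3$ are the imaginary units. O'Neill's formula and the identity $\Rm(X,K,K,X)=|\nabla_XK|^2-\frac12\Hess|K|^2(X,X)$ give, on horizontal vectors,
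\begin{gather}
\Rc(g)=\Rc(G)+\tfrac32\Hess\log k+\cS(G),\label{oneill}\\
\cS(G)(X,X)=\frac{3\,dk(X)^2}{2k^2}+\frac1{2k}\sum_a|\iota_XdK_a^\flat|^2-\frac3{4k^2}\sum_{a,b}dK_a^\flat(X,K_b)^2 .\label{S}
\end{gather}
Insert $dK_a^\flat=d\kappa_a+dA\wedge\vartheta_a+2A\langle i_a\cdot,\cdot\rangle$ and use the quaternion relations. The $i_a$ then occur only through $\vartheta_a(X)$, which equals $-\kappa_a(X)/A$ when $X$ is horizontal. \emph{We define $\cS(G)$ on all vectors by making this substitution.} The result is admissible and of first order in $G$, and its coefficient of $|dz|^2$ is exactly $6A/k$.

Given an invariant torsion-free connection $\hn$, put
\[
\Gamma=\nabla^G-\hn,\qquad W=G^{pq}\Gamma_{pq},\qquad\cW=W+\tfrac32\nabla\log k .
\]

\begin{lemma}\label{vectorlap}
For an admissible vector field $Y$,
\[
\Delta_gY+\Rc_g(Y)=G^{pq}(\Lie_Y\hn)_{pq}+[Y,\cW]+\Theta(\Lie_YG),
\]
where $\Theta(S)^\flat=(S^{pq}\Gamma_{pq})^\flat+k^{-1}\sum_adK_a^\flat(\cdot,SK_a)-\frac32k^{-2}S(K_1,K_1)\,dk$.
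\end{lemma}

\begin{proof}
The left side is $\beta_g(\Lie_Yg)$, where $\beta=\dv-\frac12d\tr$. Let $S$ and $V$ be admissible, and put $s=S(K_1,K_1)$. On either space,
\[
\beta(S)(V)=\dv(SV)-\tfrac12\langle S,\Lie_V(\text{metric})\rangle-\tfrac12V(\tr S).
\]
We have $\dv_gV=\dv_GV-\frac32V\log k$, $\tr_gS=\tr_GS-3s/k$ and $(\Lie_VG)(K_a,\cdot)=\iota_VdK_a^\flat$. Subtracting the two formulae gives
\[
\beta_g(S)=\beta_G(S)-\tfrac32S(\nabla\log k)+\tfrac32d(s/k)+k^{-1}\textstyle\sum_adK^\flat_a(\cdot,SK_a)-\frac32k^{-2}s\,dk .
\]
This is $\cW'(S)+\Theta(S)$, where $\cW'$ is the linearisation of $\cW$ in $G$. By naturality, $\cW'(\Lie_YG)=[Y,\cW]+G^{pq}(\Lie_Y\hn)_{pq}$.
\end{proof}

\section{Linear estimates in large dimensions}\label{linear}

In this section we invert a model for the linearised equation, losing only a factor $N^{o(1)}$.

\subsection{Scales and norms}
For real $\Lambda$, the solutions of
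\[
\Psi''+\Big(\frac6y-\frac y2\Big)\Psi'+\frac{10}{y^2}\Psi=\Lambda\Psi
\]
with polynomial growth are the multiples of $y^\zeta U(\Lambda+\zeta/2,\zeta+7/2,y^2/4)$, where $U$ is Tricomi's function. By its connection formula, there is a real solution $\Psi_\Lambda$ of this kind with
\begin{equation}\label{tricomi}
\Psi_\Lambda=\re(C_\Lambda y^\zeta)+O(y^{-1/2})\ \text{ as }y\to0,\qquad C_\Lambda=\frac{\mathrm{const}}{\Gamma(\Lambda+\bar\zeta/2)}\neq0 .
\end{equation}
At infinity $\Psi_0$ has an expansion in powers of $y^{-2}$. The condition $c_B\ep^{-\zeta}\in\R C_0$ holds for a geometric sequence of $\ep$, so we can fix
\[
\ep\asymp\frac1{\sqrt N\log N},\qquad c_B\ep^{-\zeta}=c_\ep C_0,\quad c_\ep\in\R,\qquad\eta=N^{-1/8}.
\]
Put $\sigma=1+\tau$, $b=\ep\sqrt\sigma$ and $g_b=b^2\varphi_{-\log b}^*g_B$. Then $\dt g_b=J_b/\sigma$, where $J_b$ is $J$ rescaled in the same way. Define
\begin{gather*}
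R^2=b^2(1+2u\circ\varphi_{-\log b}),\qquad\rho^2=\sigma+R^2,\qquad D^2=|z|^2+R^2,\qquad q=2\tau/N,\\
x=D/R,\qquad y=R/\sqrt\sigma,\qquad\Upsilon=x/\sqrt{x^2+N},\qquad w=\ep^{5/2}(1+y^{-5/2}).
\end{gather*}
Thus $R\asymp b+r$ is the curvature scale of $g_b$. By \eqref{asym}, $\dt R^2=O(\ep^2)$. We shall use
\begin{equation}\label{basic}
y\geq\ep,\quad1\leq x\la N,\quad N^{-5/4}\la w\leq2,\quad|J_b|/\sigma\lesssim\ep^2R^{-2},\quad1+R^2\dt\Upsilon\asymp1+\sqrt N/x .
\end{equation}

In this section $\nabla$, $\Delta$ and $L$ refer to $(B,g_b)$. We let $\dt$ act on tensors through their components in $g_b$-orthonormal frames adapted to the three factors. This is a metric connection, and it differs from the ordinary derivative by $O(\ep^2R^{-2})$. The Laplacian $\Delta_z$ of $\Hq^m$ acts on a coefficient of degree $\ell$ by
\[
\cB_\ell=q\,\dt^2+(1+2\ell/N)\dt ,
\]
and in addition contributes $2Nh_2$ to the $\bar h$ component. Note that $\cB_\ell$ is the radial Laplacian of $\R^{N+2\ell}$.

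We use the weights
\[
w_\lambda=w\,(\lambda+\rho^{-3/2}),\ \ \lambda\in[0,1],\qquad w_*=\ep^{3/2}(1+y^{-1/2})\rho^{-1/2},
\]
the first for $2$-tensors and the second for vector fields. All estimates are uniform in $\lambda$. For a coefficient $c$ of degree $\ell$, let $\|c\|_j$ be the supremum of $D^\ell/(\text{weight})$ times the scale-invariant $C^j$ norm of $c(\cdot,\tau)$ on $g_b$-balls of radius $R/10$. Half-integer $j$ denote H\"older norms. Put
\begin{gather*}
\|c\|_\XX=\|c\|_{5/2}+\|R\sqrt q\,\dt c\|_{3/2}+\|R^2\dt c\|_{1/2}+\|R^2q\,\dt^2c\|_{1/2},\\
\|c\|_\YY=\|R^2c\|_{1/2},\qquad\|c\|_{\YY'}=\|R^2(1+\sqrt N/x)^{-1}c\|_0 .
\end{gather*}
For tensors we sum over the coefficients in \eqref{coef}. A subscript $\lambda$ indicates the weight $w_\lambda$. Elements of $\YY$ need only be measurable in $\tau$. Where $x\leq\sqrt N$, we may integrate $\dt c$ from $\tau$ to $\tau+R^2$, and obtain
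\begin{equation}\label{axis}
\|\sqrt Nx^{-1}c\|_{1/2}\lesssim\|c\|_\XX\ \ (\ell\geq1),\qquad\|Nx^{-2}c\|_{1/2}\la\|c\|_\XX\ \ (\ell=2).
\end{equation}

\subsection{Estimates from the maximum principle}

\begin{lemma}\label{schauder}
$\|c\|_\XX\lesssim\|(\Delta+\cB_\ell)c\|_\YY+\|c\|_0$. The estimate also holds locally, on regions where $R$ and $\rho$ vary by bounded factors.
\end{lemma}

\begin{proof}
This is a partial Schauder estimate in the spirit of \cite{Brandt}. Cut off to a ball of radius $\delta R_0$ in $B$ and a $\tau$-interval of length $\delta\rho_0^2$, where $R\asymp R_0$, $\rho\asymp\rho_0$ and $\delta$ is a small constant. There $g_b$ is almost constant, and the commutators are of lower order. So it suffices to consider $(\Delta_{\R^7}+\cB_\ell)c=E$ with $c$ compactly supported. Then
\[
c=-\int_0^\infty e^{t\Delta_{\R^7}}e^{t\cB_\ell}E\,dt .
\]
The function $(|z|^2+R_0^2)^{-\ell/2}$ is superharmonic on $\R^{N+2\ell}$, so $e^{t\cB_\ell}$ is a contraction in the corresponding weighted supremum norm. The usual heat kernel estimates on $\R^7$ therefore bound $\|c\|_{5/2}$, and the equation then bounds $\cB_\ell c$.

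Next, $(1+2\ell/N)\dt c$ is the average of $\cB_\ell c$ over the ball of radius $|z|$ in $\R^{N+2\ell}$. This bounds $\dt c$, and hence $q\dt^2c$. Finally $\sqrt q\,\dt=\partial_{|z|}$ and $\partial_{|z|}^2=q\dt^2+N^{-1}\dt$, so the mixed term follows by interpolation.
\end{proof}

\begin{lemma}\label{stable}
Suppose that $\ell\geq1$, or that the weight is $w_*$. Then $\Delta+\cB_\ell:\XX\to\YY$ is an isomorphism, and $(\Delta+\cB_\ell)c=E$ implies $\|c\|_0\lesssim\|E\|_{\YY'}$ and $\|c\|_\XX\lesssim\|E\|_\YY$.
\end{lemma}

\begin{proof}
Each weight is a positive combination of functions $(1+y^{-p})\rho^\nu$, with $p\in\{\frac12,\frac52\}$ and $-\frac32\leq\nu\leq0$. We have $\Delta\rho^\nu\leq0$, since $\Delta\rho^2=14$ and $|\nabla\rho^2|^2\leq(4+o(1))\rho^2$. Also $\dt D^2=2N+O(\ep^2)$. So $\Omega=\rho^\nu D^{-\ell}$ satisfies
\[
(\Delta+\cB_\ell)\Omega\leq-c\,\Omega\,(\rho^{-2}+\ell ND^{-2}).
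\]
Solving a Poisson equation on $B$ and rescaling gives $v\asymp y^{-p}$ with $\Delta v\leq-cvR^{-2}$ and scale-invariant derivative bounds. Put
\[
\Phi=\Omega\big(\chi(y)v+C_1+c_1(\chi(y)v+1)(2-\Upsilon)\big).
\]
For small $y$ the term $\Delta v$ dominates the errors, which are $O(v/\sigma)$. For the remaining $y$ the term with $C_1$ dominates, if $C_1$ is large. Taking $c_1$ small and using \eqref{basic}, we get
\[
(\Delta+\cB_\ell)\Phi\leq-c\,\Phi R^{-2}(1+\sqrt N/x).
\]
Moreover $\Phi\asymp(1+y^{-p})\Omega$ tends to zero at infinity. Kato's inequality, the maximum principle on an exhaustion of $B\times\R^{N+2\ell}$, and Lemma \ref{schauder} give the result.
\end{proof}

\subsection{The components of degree zero}
These contain the unstable modes. Let $\mathsf H$ be the space of invariant pairs $(h_0,\bar h)$ in $L^2(B,g_\ep,e^{-R^2/4})$, with norm $|\cdot|_{\mathsf H}$. The operator $\mathsf A=L-\frac12\nabla_Z$ is self-adjoint on $\mathsf H$, where $L\bar h=\Delta\bar h$. Its spectrum is discrete and bounded above by $C\ep^{-2}$.

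We divide the spectrum into $O(\log N)$ pieces, and attach a number $\kappa$ to each: the piece $\{0\}$ with $\kappa=1$; positive and negative dyadic intervals with $|\Lambda|\asymp\kappa^2\lesssim\ep^{-2}$; and $(-\infty,-C\ep^{-2}]$ with $\kappa=\ep^{-1}$. Part (i) below shows that $\kappa\gtrsim1$.

\begin{lemma}\label{spectrum}
{\rm(i)} There is $\delta_0>0$ such that, for large $N$, the only eigenvalue of $\mathsf A$ in $[-\delta_0,\frac34+\delta_0]$ is $0$. The kernel is spanned by $(g_\ep,0)$ and $(0,1)$.

{\rm(ii)} The projection $P$ onto any piece satisfies $|R^{-1}Ph|_{\mathsf H}\la\kappa|Ph|_{\mathsf H}$ and $|Ph|_{\mathsf H}\la\kappa|Rh|_{\mathsf H}$. For a positive piece, also $\kappa|Ph|_{\mathsf H}\la|\nabla h|_{\mathsf H}+|R^{-1}h|_{\mathsf H}$.
\end{lemma}

\begin{proof}
Suppose $|\mathsf Ah|_{\mathsf H}\lesssim\kappa^2|h|_{\mathsf H}$ with $1\lesssim\kappa\lesssim\ep^{-1}$. Apply Lemma \ref{lemB}(ii), rescaled, to $\chi(\kappa R)h$, treating $\bar h$ as the tensor $\bar hg_\ep$. Caccioppoli's inequality bounds $R\nabla h$ in $L^2(R\leq2/\kappa)$ by $C|h|_{\mathsf H}$. We obtain
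\begin{equation}\label{local}
\|R^{\delta-1}h\|_{L^2(R\leq1/\kappa)}\leq C_\delta\,\kappa^{1-\delta}|h|_{\mathsf H}.
\end{equation}

(i) Otherwise there is a sequence $N\to\infty$ with unit eigenvectors, orthogonal to the two given ones, whose eigenvalues tend to some $\Lambda\in[0,\frac34]$. No mass is lost at the tip, by \eqref{local}, or at infinity, because of the Gaussian weight. So a subsequence converges to a non-zero eigenvector on the cone.

For the first three components in \eqref{conemodes} and for $\bar h$, the singular solution at the tip is not square integrable. Integration by parts and the orthogonality then show that these components vanish. Hence the limit is a multiple of $\Psi_\Lambda(r)e$.

Now apply Green's formula on $\{R\leq r_1\}$ to the eigenvector $h$ and the Jacobi field $c_\ep^{-1}J_\ep$. The latter is $O(R^{-5/2})$ and converges to $-\frac12\re(\zeta C_0r^\zeta)e$. As $Lh$ is bounded in $L^2(R\leq1)$, the boundary Wronskian is $O(r_1)$. Letting $N\to\infty$ and then $r_1\to0$ gives $C_\Lambda/C_0\in\R\zeta$. By \eqref{tricomi},
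\[
\arg(C_\Lambda/C_0)=\arg\Gamma(\Lambda+\zeta/2)-\arg\Gamma(\zeta/2).
\]
This increases strictly with $\Lambda$, since $\Gamma'/\Gamma$ has positive imaginary part in the upper half-plane. It equals $0$ at $\Lambda=0$ and $\arg\zeta\in(0,\pi)$ at $\Lambda=1$. So $C_\Lambda/C_0\notin\R\zeta$ for $\Lambda\in[0,1)$, a contradiction.

(ii) Since $R\geq\ep$, the first estimate follows from \eqref{local} with $\delta$ arbitrarily small, and it is trivial for the unbounded piece. The second is its dual. For a positive piece, $\phi=\mathsf A^{-1}Ph$ satisfies $\langle\mathsf A\phi,\phi\rangle\geq0$. Thus $|\nabla\phi|_{\mathsf H}\lesssim|R^{-1}\phi|_{\mathsf H}\la\kappa^{-1}|Ph|_{\mathsf H}$. Now integrate by parts in $|Ph|_{\mathsf H}^2=\langle h,\mathsf A\phi\rangle$.
\end{proof}

The kernel of $\mathsf A$ will be removed by a choice of gauge. Let $\pi_1(\tau)$ and $\pi_2(\tau)$ be the averages of $\tr h_0$ and $\bar h$ over $(B,g_b)$ with weight $e^{-y^2/4}$. Define
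\[
\Pi h=\pi_1\Lie_{\chi(y)Z}\,g_b+2\pi_2\chi(y)N^{-1}|dz|^2,\qquad\LL=L+\Delta_z-\sigma^{-1}\Pi,
\]
where the Lie derivative is taken on $B$. Write $\|h\|_{\tau=0}$ for the supremum over $\{\tau=0\}$ of $w^{-1}(|c|+R|\nabla c|)$, where $c=(h_0,\bar h)$.

\begin{thm}\label{inverse}
{\rm(a)} $\LL:\XX_\lambda\to\YY_\lambda$ has a right inverse $\cR$ with
\[
\|\cR E\|_\XX\la\|E\|_\YY,\qquad\|\cR E\|_0\la\|E\|_{\YY'}^{1/4}\|E\|_\YY^{3/4}.
\]
{\rm(b)} Every $h\in\XX_\lambda$ satisfies $\|h\|_\XX\la\|\LL h\|_\YY+\|h\|_{\tau=0}$.
\end{thm}

\begin{proof}
Lemma \ref{stable} deals with $h_1$ and $h_2$. By \eqref{axis}, the resulting source $2Nh_2$ has $\YY$ norm $\la\|E\|_\YY$. Taking the geometric mean of \eqref{axis} and the bound on $\|h_2\|_0$ shows that its $\YY'$ norm is $\la(\|E\|_{\YY'}\|E\|_\YY)^{1/2}$. It remains to treat degree zero, with exponents $\frac12,\frac12$ in (a).

\smallskip
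\emph{Step 1: an operator with a maximum principle.} Let
\[
\LL_0=L+\cB_0-M_2\,\chi(y/M_1)R^{-2},\qquad\Phi=w_\lambda\,e^{-C_1\sigma/\rho^2}(2-\Upsilon).
\]
For large $y$ we have $\dt(\sigma/\rho^2)\geq\frac12R^{-2}$, while $|\Rm|\lesssim R^{-2}$ everywhere. Choosing $C_1$, $M_1$, $M_2$ large in this order gives
\[
\big(\Delta+\cB_0+2|\Rm|-M_2\chi(y/M_1)R^{-2}\big)\Phi\leq-c\,\Phi R^{-2}(1+\sqrt N/x).
\]
We may arrange that $\rho\Phi$ is a supersolution too, which gives uniqueness. Hence $\LL_0$ is invertible, with the estimates of Lemma \ref{stable}.

For $M_1\leq y\leq\log N$ the function $e^{y^2/5}$ satisfies
\[
\sigma e^{-y^2/5}(\Delta+\cB_0)e^{y^2/5}=\big(\tfrac4{25}-\tfrac15\big)y^2+O(1).
\]
After enlarging $M_1$ and $M_2$, it follows that
\begin{equation}\label{gauss}
\Phi\min\big(1,e^{(y^2-y_0^2)/5}\big)\ \text{ is a barrier for $\LL_0$ as well, if }y_0\leq\log N .
\end{equation}

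\smallskip
\emph{Step 2: separation of variables.} The flow of $Z$ gives a homothety from $(B,g_\ep)$ to $(B,g_b)$, under which $y$ becomes $R$. In these coordinates, differentiation in $\tau$ is $\tilde\partial=\dt+\frac1{2\sigma}\nabla_Z$. Consider
\[
\LL_1=q\tilde\partial^2+\tilde\partial+\sigma^{-1}(\mathsf A-\Pi).
\]
Then $\LL_1-\LL=q(\tilde\partial^2-\dt^2)$ has norm $\la N^{-1/2}$ from $\XX$ to $\YY$ on $\{y\leq2\log N\}$.

Put $\mathsf w=\ep^{5/2}(\lambda+\sigma^{-3/4})$. Since $y^{-7/2}$ has norm $\la1$ in $\mathsf H$, we have $|y\sigma E|_{\mathsf H}\la\mathsf w\|E\|_\YY$. We claim that $\LL_1h=E$ has a unique bounded $\mathsf H$-valued solution with prescribed positive spectral part at $\tau=0$, and that
\begin{equation}\label{model}
\sup_\tau\mathsf w^{-1}|y^{-1}h|_{\mathsf H}\la\sup_\tau\mathsf w^{-1}|y\sigma E|_{\mathsf H}+\ep^{-5/2}\sum_{P\text{ positive}}\kappa\,|Ph(0)|_{\mathsf H}.
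\end{equation}

The averages of $\tr\Lie_{\chi Z}g_\ep$ and of $2\chi$ are $\asymp1$; for the first, integrate by parts. So the $\pi_i$ satisfy equations with operator $\cB_0-c_i/\sigma$, $c_i\asymp1$, for which $\mathsf w$ is a barrier. Once the $\pi_i$ are estimated, we move $\Pi h$ to the right side. On a negative piece, the same barrier applied to $|Ph|_{\mathsf H}$ gives
\begin{equation}\label{piece}
\sup\mathsf w^{-1}|Ph|_{\mathsf H}\la\kappa^{-2}\sup\mathsf w^{-1}|\sigma PE|_{\mathsf H}.
\end{equation}
Uniqueness holds because a small positive power of $\sigma$ is a supersolution.

For a positive eigenvalue $\Lambda$, we solve $qc''+c'+\Lambda c/\sigma=E_\Lambda$ forwards from $\tau=0$. The function
\[
I=q^2c'^2+qcc'+\Big(\frac12-\frac1N+\frac{q\Lambda}\sigma\Big)c^2
\]
satisfies $I\gtrsim q^2c'^2+c^2$, and direct differentiation gives
\[
I'\leq-\Big(1-\frac4N\Big)\Big(qc'^2+\frac\Lambda\sigma c^2\Big)+(2qc'+c)E_\Lambda .
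\]
Hence $(\sqrt I)'\leq-\tilde\Lambda\sqrt I/\sigma+C|E_\Lambda|$. Here $\tilde\Lambda=(1-o(1))\Lambda$ if $\Lambda\leq\sqrt N$. Otherwise we can take $\tilde\Lambda=c\Lambda/\log^2N$, because $q\Lambda/\sigma\lesssim\log^2N$. In both cases $\tilde\Lambda\geq\frac34+\delta_0/2$. Integration gives \eqref{piece} on positive pieces, with the additional term $\ep^{-5/2}|Ph(0)|_{\mathsf H}$. Summing over the pieces with Lemma \ref{spectrum}(ii) proves \eqref{model}.

\smallskip
\emph{Step 3: proof of (b).} Apply \eqref{model} to $\chi(y/\log N)h$. The cut-off errors are smaller than any power of $N$ in $\mathsf H$, and Lemma \ref{spectrum}(ii) bounds the initial term. So the left side of \eqref{model}, and likewise $\sup\mathsf w^{-1}|\pi_i|$, is
\[
\la\|\LL h\|_\YY+\|h\|_{\tau=0}+N^{-1/2}\|h\|_\XX .
\]
The left side of \eqref{model} controls the $L^2$ averages of $h/w_\lambda$ over the dyadic annuli in $\{y\leq4M_1\}$, for each $\tau$. By interpolation, $\|(\LL-\LL_0)h\|_\YY$ is at most a small multiple of $\|h\|_\XX$ plus a constant times the quantities just estimated. Now use $\|h\|_\XX\lesssim\|\LL_0h\|_\YY$.

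\smallskip
\emph{Step 4: proof of (a).} Let $h^{(1)}=\LL_0^{-1}E$. Then $E^{(1)}=E-\LL h^{(1)}$ is supported in $\{y\leq2M_1\}$, and
\[
\|E^{(1)}\|_\YY\lesssim\|h^{(1)}\|_{1/2}\lesssim(\|E\|_{\YY'}\|E\|_\YY)^{1/2}.
\]
Normalise $\|E^{(1)}\|_\YY=1$. Solve $\LL_1h'=E^{(1)}$ with zero positive initial part, and put $h^{(2)}=\chi(y-y_0)h'$. By \eqref{model}, the local form of Lemma \ref{schauder} in the new coordinates, and interpolation, $\|h^{(2)}\|_\XX\la e^{y_0^2/7}$.

We have $\LL h^{(2)}=E^{(1)}+E^{(2)}+E^{(3)}$. The commutator $E^{(2)}$ is supported in $\{y\geq y_0\}$ and has norm $\la e^{y_0^2/7}$. The term $E^{(3)}$ comes from $\LL-\LL_1$ and from the effect of the cut-off on the $\pi_i$, and has norm $\la N^{-1/2}e^{y_0^2/7}+e^{-y_0^2/9}$. Put $h^{(3)}=-\LL_0^{-1}E^{(2)}$. By \eqref{gauss}, $\|(\LL-\LL_0)h^{(3)}\|_\YY\la e^{-y_0^2/20}$.

Choose $y_0$ with $e^{y_0^2}=N^{o(1)}$, but so large that $e^{-y_0^2/20}$ beats the factors $N^{o(1)}$ above. Then $E\mapsto h^{(1)}+h^{(2)}+h^{(3)}$ is a right inverse up to an error $o(1)\|E^{(1)}\|_\YY$, and a Neumann series completes the proof.
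\end{proof}

\begin{defn}
An operator $\cK:\XX\to\YY$ is \emph{negligible} if
\[
\|\cK h\|_\YY\la\|h\|_{3/2}+\eta\|h\|_\XX,\qquad\|\cK h\|_{\YY'}\la\eta\|h\|_\XX .
\]
\end{defn}

Operators of norm $\la\eta$ are negligible. So are operators of the form $x^{-1}(R^{-2}*h+R^{-1}*\nabla h)$ with bounded coefficients, since $x^{-1}(1+\sqrt N/x)^{-1}\leq N^{-1/2}$.

\begin{cor}\label{perturb}
Let $\cK$ be negligible for all the weights concerned.
\begin{itemize}
\item[(a)] $\LL+\cK:\XX_\lambda\to\YY_\lambda$ has a right inverse of norm $\la1$.
\item[(b)] If $h\in\XX_1$, then $\|h\|_{\XX_0}\la\|(\LL+\cK)h\|_{\YY_0}+\|h\|_{\tau=0}$.
\item[(c)] For vector fields, $(\Delta+\Delta_z+\cK)Y=E$ has a solution with $\|Y\|_\XX\la\|E\|_\YY$ and $\|Y\|_0\la\|E\|_{\YY'}+\eta\|E\|_\YY$.
\end{itemize}
\end{cor}

\begin{proof}
By Theorem \ref{inverse}(a) and interpolation, $\|\cR\cK h\|_{3/2}\la\eta^{1/10}\|h\|_\XX$. Thus $(\cK\cR)^2$ has norm $\la\eta^{1/10}$, and $1+\cK\cR$ is invertible. This proves (a). The same argument with Lemma \ref{stable} proves (c).

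For (b), take $\lambda>0$ and apply Theorem \ref{inverse}(b) to $h+\cR\cK h$. This bounds first $\|h\|_{3/2}$, and then $\|h\|_\XX$, by the right side of (b) plus $N^{o(1)}\eta^{1/10}\|h\|_\XX$. Absorb the last term and let $\lambda\to0$.
\end{proof}

\section{Existence of the Ricci-flat metric}\label{exist}

We now build an approximate solution and correct it. We also need its derivative along $\xi_0=Z+z$. For this purpose we allow $\sigma=\tau_0+\tau$ with $\tau_0$ near $1$ in all definitions. Pulling back by the time $t$ flow of $\xi_0$ and multiplying by $e^{-2t}$ replaces $\tau_0$ by $e^{-2t}\tau_0$. So $\Lie_{\xi_0}-2=-2\partial_{\tau_0}$ at $\tau_0=1$ on each of the approximate metrics below.

For an admissible tensor put $|h|=\sum D^\ell|c|$, summed over its coefficients. In this section $h=O(f)$ means that
\[
R^j|\nabla^jh|+\rho^2R^j|\nabla^j\partial_{\tau_0}h|\la f\quad\text{for each fixed }j,
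\]
where $\nabla$ differentiates along $B$.

\subsection{The equation}
Put $\hat G=\hat g+|dz|^2$, where
\begin{equation}\label{ghat}
\hat g=g_b+(1-\chi(r/b))\big(c_\ep\Psi_0(r/\sqrt\sigma)-\re(c_B(r/b)^\zeta)\big)e .
\end{equation}
By the choice of $\ep$, the added term has size at most $C\ep^{5/2}(1+y^{-1/2})\lesssim\ep^2$. Without the cut-off it is TT on the cone, and $L+\dt$ maps it to minus the leading term of $J_b/\sigma$. For $y\geq1$ we have $\hat g=g_C+c_\ep\Psi_0e$ up to terms of size $(b/r)^5$. Therefore
\begin{equation}\label{shrinker}
\dt\hat g-2\Rc(\hat g)=O(\ep^2wR^{-2}),\qquad\dt\hat g=O(w\rho^{-2}),\qquad q\,\dt^2\hat g=O(N^{-1}w\rho^{-2}).
\end{equation}

Let $\hn$ be the torsion-free connection on $B\times\Hq^m$ whose only non-zero Christoffel symbols are those of $\hat g$ along $B$. Its curvature $\hat R$ consists of $\Rm(\hat g)$ and of mixed components $O(N^{-1/2}wR^{-2})$. Also $\hn\hat G=O(N^{-1/2}wR^{-1})$. The computation of \cite[Lemma 2.1]{Shi} gives
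\begin{equation}\label{deturck}
\cD(G):=-2\Rc(G)+\Lie_WG=G^{pq}\hn_p\hn_qG+G^{-1}*G*\hat R+G^{-1}*G^{-1}*\hn G*\hn G .
\end{equation}
In the last term, the two free indices lie on different factors $\hn G$.

We record how to estimate these terms independently of $N$. For an admissible $h$ put
\begin{align*}
[h]_1&=\sum D^\ell\big(|\nabla c|+DN^{-1}|\dt c|+\ell\sqrt ND^{-1}|c|\big),\\
[h]_2&=\sum D^\ell\big(|\nabla^2c|+R^{-1}|\nabla c|+R^{-2}|c|+\sqrt q\,|\nabla\dt c|+q|\dt^2c|+N^{-1}|\dt c|\big).
\end{align*}
Then
\begin{equation}\label{product}
|\hn h*\hn h'|\lesssim[h]_1[h']_1,\qquad|h^{pq}\hn_p\hn_qh'|\lesssim|h|\,[h']_2 .
\end{equation}
Indeed, each tensor is a sum of boundedly many monomials in $z$ and the metric $\delta$ of $\Hq^m$. Count a factor $D$ for each $z$, and a factor $\sqrt N$ for each $\delta$ in $\hn h$. A factor $N$ arises only from a closed loop of indices, or from the normalisation of $\bar h$ when the result contains $\delta$. In $\hn h*\hn h'$ either case uses a $\delta$ from both factors. In the second product either case uses a $\delta$ which carries a factor $N^{-1}$ from \eqref{coef}. By \eqref{basic} and \eqref{axis}, $R[h]_1+R^2[h]_2\la w_\lambda\|h\|_{\XX_\lambda}$, and the same holds for the H\"older norms.

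Next define
\[
V(G)=\Big(\frac6k+\frac9{ND^2}\Big)z+\frac{24}{5D^2}Z,\qquad\cT(G)=-2\cS(G)+\Lie_{V(G)}G .
\]
The terms $\mp12Ak^{-1}|dz|^2$ cancel exactly. Since $k\asymp D^2$, inspection of \eqref{S} shows that the linearisation of $\cT$ near $\hat G$ obeys
\begin{equation}\label{Tlin}
|\cT'(h)|\la D^{-2}(|h|+R|\nabla h|)+N^{-1}|\dt h|,
\end{equation}
with the corresponding bound for its second derivative.

For $\hat G$ and $R\ll D$, the leading part of \eqref{S} is
\[
\frac{6|dz|^2}k-\frac{3\theta^2}{D^4}+\frac2{D^2}\sum_a\langle\nabla K_a^B,\nabla K^B_a\rangle,
\]
where $K_a^B$ is the component of $K_a$ along $B$. On the cone, the last sum is $\frac{12}5g_C$ plus a constant multiple of $e_\times$. It has no component along the unstable direction $e$, because $\Sp(1)$ acts on the two spheres in the same way. Thus, for a constant $c_\times$,
\begin{equation}\label{Thatexp}
\cT(\hat G)=\frac{18|dz|^2}{ND^2}-\frac{18\theta^2}{D^4}-(1-\chi(r/b))\frac{2c_\times e_\times}{D^2}+O\Big(\frac R{D^3}+\frac{w+N^{-1}}{D^2}+\frac w{NR^2}\Big).
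\end{equation}
Here and below $e_\times$ is the tensor of the cone.

\subsection{An approximate solution}
Rescale the eigentensors of Lemma \ref{lemB}(iii) to $(B,g_b|_{\tau=0})$, and keep the names $\psi_j,\Lambda_j$. Thus $\Lambda_1\asymp\ep^{-2}$. Put
\begin{equation}\label{H}
H=-\eta\sum_je^{-\Lambda_j\tau}\psi_j,
\end{equation}
summed over the $O(\log N)$ indices for which $\Lambda_j\geq\eta^{-1}$ when $\tau_0=1$. Then $H$, $R^2\dt H$ and $R^2\tau\dt^2H$ are $O(\eta w)$. Moreover $H$ is annihilated by $L|_{\tau=0}+\dt$. Replacing $L|_{\tau=0}$ by the operator of $\hat g$ costs a factor $\tau+\ep^2$, and $\tau e^{-\Lambda_j\tau/2}\lesssim\eta$. With \eqref{shrinker}--\eqref{product} this gives
\begin{equation}\label{errH}
\cD(\hat G+H)=O(\eta^2wR^{-2}).
\end{equation}

\begin{lemma}\label{approx}
There is an admissible $f=O(N^{-1})$ such that $G_0=\hat G+H+f$ satisfies
\[
(\cD+\cT)(G_0)=O(\eta^2wR^{-2}).
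\]
The terms in $R[f]_1$ are $O(N^{-1/2})$, and $R^2\dt f$ and $R^2q\,\dt^2f$ are $O(x^{-2}+N^{-1/2})$.
\end{lemma}

\begin{proof}
Write $\cE(f)=(\cD+\cT)(\hat G+H+f)-\cD(\hat G+H)$ and
\[
e_*=(N^{-3/2}+N^{-1}w)(1+\sqrt N/x).
\]
We first cancel the explicit terms in \eqref{Thatexp}. The equation
\[
\Xi''+\Big(\frac6t-\frac t2\Big)\Xi'-\frac{10}{t^2}\Xi=c_\times
\]
has the barriers $Ct^{3/2}$ and $C(C'+\log(2+t))$. So it has a solution with $|(t\partial_t)^j\Xi|\lesssim\log(2+t)$ for each $j$. Put
\[
f^{(0)}=-\frac{9\theta^2}{ND^2}+\frac{1-\chi(r/b)}N\,\Xi\big(\sqrt{2N}\,r/D\big)\,e_\times .
\]
We have $\Delta_z(\theta^2D^{-2})=2D^{-2}|dz|^2-2ND^{-4}\theta^2+O(D^{-2})$. Together with \eqref{conemodes}, this shows that $(L+\Delta_z)f^{(0)}$ cancels the three explicit terms up to $O(e_*R^{-2})$. Also $R[f^{(0)}]_1\la N^{-1}+N^{-1/2}x^{-1}$. So \eqref{product} and \eqref{Tlin} give
\[
R^2\cE(f^{(0)})=O(x^{-3}+wx^{-2}+e_*).
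\]

The remaining error is large only near $\{z=0\}$, and we remove it by ordinary differential equations. Fix a large constant $M_3$, and consider $(M_3R^{-2}-\Delta_z)f'=E$ over each point of $B$. If $R^2E$ is $O(x^{-3})$, $O(wx^{-2})$ or $O(e_*)$, then a barrier for a coefficient of degree $\ell$ is $D^{-\ell}$ times
\[
N^{-1}x^{-1},\qquad N^{-1}w\log(2+Nx^{-2}),\qquad(N^{-3/2}+N^{-1}w)(2-\Upsilon)
\]
respectively. This follows from $\dt D^2=2N+O(\ep^2)$ and $|\dt\log w|\lesssim R^{-2}$. By the averaging argument of Lemma \ref{schauder}, $\dt f'$ and $q\dt^2f'$ obey the bound assumed for $E$. We solve for $f'_2$ first; integration in $\tau$ as in \eqref{axis} shows that the source $2Nf'_2$ obeys that bound too. Derivatives along $B$ and in $\tau_0$ are estimated by differentiating the equation.

Apply this with $E=\cE(f^{(0)})$. We get $f^{(1)}=O(N^{-1}x^{-1}+N^{-3/2}+N^{-1}w)$ with $R[f^{(1)}]_1\la N^{-1/2}x^{-2}+e_*$. By \eqref{product} and \eqref{Tlin}, the new error satisfies
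\[
R^2|\cE(f^{(0)}+f^{(1)})|\la\sum_{j\leq2}R^j|\nabla^jf^{(1)}|+(w+N^{-1/2})R[f^{(1)}]_1+N^{-1}R^2\big([f^{(1)}]_2+|\dt f^{(1)}|\big).
\]
Here we used that $H$ has only components along $B$. The same estimate holds for the derivatives, so $R^2\cE(f^{(0)}+f^{(1)})=O(e_*)$.

Repeat the step once. This gives $f^{(2)}=O(N^{-3/2}+N^{-1}w)$ with $R[f^{(2)}]_1\la e_*$. For $f=f^{(0)}+f^{(1)}+f^{(2)}$, the same inequality yields
\[
R^2\cE(f)=O(N^{-3/2}+N^{-1/2}w)=O(\eta^2w),
\]
since $N^{-5/4}\la w$. Now add \eqref{errH}.
\end{proof}

\subsection{The exact solution}
For $h\in\XX_1$ put
\[
V_h=-\sigma^{-1}\chi(y)(\pi_1Z+N^{-1}\pi_2z),\qquad\cP(h)=(\cD+\cT)(G_0+h)+\Lie_{V_h}(G_0+h).
\]

\begin{thm}\label{solution}
For large $N$ there is $h$ with $\cP(h)=0$ and
\[
\|h\|_{\XX_1}+\|\Lie_{\xi_0}h-2h\|_{\XX_0}\la\eta^2 .
\]
The metric $g$ induced on $M$ by $G=G_0+h$ is complete and Ricci-flat, and $\cW=-V(G)-V_h$.
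\end{thm}

\begin{proof}
If $\|h\|_{\XX_1}\leq\eta$, then $\cP'(h)-\LL$ is negligible for every $w_\lambda$. Indeed, $\Lie_{V_h}\hat G$ equals $-\sigma^{-1}\Pi h$ up to an operator of norm $\la N^{-1/2}$. The operator \eqref{Tlin} is negligible. So is the term in \eqref{deturck} in which the variation of $G^{-1}$ multiplies $\hn^2f$, by Lemma \ref{approx}. All other terms have norm $\la\eta$ by \eqref{product}. The same estimates give $\|\cP'(h)-\cP'(0)\|\la\|h\|_{\XX_1}$. Since $\|\cP(0)\|_{\YY_1}\la\eta^2$, Corollary \ref{perturb}(a) and the contraction principle give a solution with $\|h\|_{\XX_1}\la\eta^2$.

Let $h_t$ be $e^{-2t}$ times the pull-back of $h$ by the flow of $\xi_0$. It solves the equation with $\tau_0=e^{-2t}$. Differentiating $\cP(0)$, or a coefficient of $\cP$, in $\tau_0$ gains a factor $\rho^{-2}$. So for $\tau_0=1$ we have $\|\cP(h_t)-\cP(h)\|_{\YY_0}\la|t|\eta^2$. This difference equals $(\LL+\cK)(h_t-h)$ with $\cK$ negligible, and $\|h_t-h\|_{\tau=0}\lesssim|t|\,\|h\|_{\XX_1}$. Corollary \ref{perturb}(b) gives the second estimate as $t\to0$.

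Now fix $N$. The metric $G$ is complete and of class $C^{1,1}$. By \eqref{oneill},
\begin{equation}\label{down}
-2\Rc(g)+\Lie_Ug=\cP(h)|_{\text{horizontal}},\qquad U=\cW+V(G)+V_h .
\end{equation}
The field $U$ is Lipschitz and tends to zero at infinity. The Bianchi identity gives $\Delta U+\Rc(U)=0$ weakly, and therefore $(\Delta+\nabla_U)|U|^2=2|\nabla U|^2\geq0$. So $U=0$ by the maximum principle.
\end{proof}

By \cite{DK}, $g$ is smooth in its harmonic atlas, which is $C^2$-compatible with the given one.

\section{An expanding harmonic vector field}\label{convex}

In this section we correct $\xi_0$ to a harmonic field and prove Theorem \ref{flat}. Put $T=\Lie_{\xi_0}G-2G$. By Section \ref{exist},
\begin{equation}\label{T}
|T|\la(w+N^{-1})\rho^{-3/2}\lesssim w_*/R,\qquad T=-2J_b/\sigma+o(1),
\end{equation}
and both statements hold with two scale-invariant derivatives along $B$.

\begin{lemma}\label{harmonic}
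There is an admissible $Y$ such that $\xi=\xi_0+Y$ is harmonic on $(M,g)$ and
\[
\|Y\|_1+\|R\sqrt q\,\dt Y\|_0=o(1).
\]
\end{lemma}

\begin{proof}
We use Lemma \ref{vectorlap} with $\cW=-V(G)-V_h$. The first term of $\Theta$ has coefficient $\la\eta/R$. The other two involve only $SK_a$, and are bounded by $CD^{-2}\sum|SK_a|$. Since $V(G)$ has size $1/D$, it follows from \eqref{axis} and \eqref{product} that $\Delta_g$ differs from the model operator $\Delta+\Delta_z$ by a negligible operator.

We claim that
\begin{equation}\label{source}
|\Delta_g\xi_0|\la(\eta+x^{-1})\,w_*R^{-2},
\end{equation}
including the H\"older norm. As $\Theta(G)=\cW$, we have
\[
\Delta_g\xi_0=G^{pq}(\Lie_{\xi_0}\hn)_{pq}+([\xi_0,\cW]+2\cW)+\Theta(T).
\]
The last term obeys \eqref{source} by \eqref{T}. The middle term measures the failure of $V(G)+V_h$ to be homogeneous. It is $\la|T|D^{-1}+\ep^2D^{-3}+\eta^2w_*R^{-2}$, which also obeys \eqref{source}.

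In the first term, $\Lie_{\xi_0}\hn=-2\partial_{\tau_0}\hn$ has size $w\rho^{-2}R^{-1}$. This suffices where $y\geq\ep/\eta$. Where $y\leq\ep/\eta$, we have $\partial_{\tau_0}\hat g=J_b/\sigma$ up to an error of size $y^2w/\sigma$. The variation of the connection in the direction $J_b$ has zero $g_b$-trace, because $J_b$ is TT, and $|G-g_b-|dz|^2|\la\eta$. This proves \eqref{source}.

Corollary \ref{perturb}(c) now gives $Y$ with $\|Y\|_\XX\la1$ and $\|Y\|_0\la\eta$, and we interpolate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flat}]
(i) Let $S=\frac12\Lie_\xi G$. Since $w_*\lesssim R$, Lemma \ref{harmonic} and \eqref{T} give, in operator norm,
\[
S=|dz|^2+\frac1\sigma(g_b-J_b)+\frac\tau\sigma g_b+o(1).
\]
Let $d$ be the $g_b$-distance from the core, divided by $b$. By Lemma \ref{lemB}(i), $S\geq c\,G$ unless $\tau\leq1$ and $d$ is smaller than a fixed small constant. Consider this remaining region, where $\hat g=g_b$. Write $X_1,X_2,X_z$ for the components of a vector $X$ along the two spheres and along $\Hq^m$. The form $S$ is uniformly positive on $\{X_2=0\}$. By invariance it couples $X_2$ only to $X_1$.

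Let $G_{22}\gamma_2$ be the restriction of $G$ to the second sphere, and let $\mathsf m(\tau)$ be the value of $\tau\dt\log G_{22}$ on the core. The component of $S$ along this sphere is $\frac12\xi\log G_{22}$. By the $C^2$ estimate in \eqref{T} and Lemma \ref{lemB}(i),
\[
c\,d^2\leq\tfrac12\xi_0\log G_{22}-\mathsf m\leq Cd^2 .
\]
Also $|Y_0|=o(bd)$, $Y_1=o(1)$ and $|\nabla\log G_{22}|\lesssim d/b$. So $Y\log G_{22}=o(|\mathsf m|+d^2)$.

The $e_\times$ components of $G$ and $T$ vanish on the core and are small in $C^1$, so they are $o(d)$. The same then holds for $S$. Absorbing this mixed term, we obtain
\begin{equation}\label{Slower}
S(X,X)\geq c\,|X-X_2|^2+(1+o(1))\,\mathsf m\,|X_2|^2 .
\end{equation}

Put $t=\tau/\ep^2$. The contribution of $g_b$ to $\mathsf m$ is $\tau/\sigma$. The contribution of $H$ is at least $c\eta\sum\Lambda_j\tau e^{-\Lambda_j\tau}$, and for $\tau\leq\eta$ this is at least $c\eta\min(1,t)$. On the core $\xi_0=2\tau\dt$. So the contribution of $f$ has absolute value $\la N^{-1}$. By the two estimates of Theorem \ref{solution}, that of $h$ has absolute value $\la\eta^2\min(1,t)$. Hence
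\[
\mathsf m\geq c\,\eta\min(1,t)-N^{-1+o(1)}.
\]

If $X$ is horizontal, then $\kappa_a(X)=-A\vartheta_a(X)$, so $b|X_2|\lesssim b|X_1|+|z||X_z|$. Thus $|X_2|^2\lesssim(1+Nt)|X-X_2|^2$. Since
\[
\frac1{1+Nt}+\eta\min(1,t)\gtrsim\sqrt{\eta/N}=N^{-9/16},
\]
\eqref{Slower} gives $S\geq cN^{-9/16}G$ on horizontal vectors. This proves (i).

\smallskip
(iv) By Lemma \ref{lemB}(iii), there is a compactly supported invariant $\psi$ on $B$ with $\int|\nabla\psi|^2-2\Rm(\psi,\psi)<0$. Rescale it to $b=\sqrt2\,\ep$, and multiply it by a cut-off function of $(|z|-\sqrt{2N})/(Kb)$, where $K$ is a large constant. Restrict the result to horizontal vectors.

On its support $\tau=1+o(1)$. The volume density of the quotient is a constant times $|z|^{N-1}A^{(N-1)/2}k^{-3/2}$ times that of $B\times\R$, up to a factor $1+o(1)$. This expression is constant up to a factor $1+o(1)$, because $\bar h=o(1)$ and
\[
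Nb/|z|\asymp1/\log N .
\]
When one argument is a unit vector along $B$, the O'Neill tensor has squared norm $\lesssim N/D^2=o(b^{-2})$. We also have $b|\hn G|=o(1)$. Our tensor has rank at most $7$, so its curvature term involves only a $7$-plane which is $o(1)$-close to $TB$. On that plane the curvature of $g$ differs from that of $g_b$ by $o(b^{-2})$. So after normalisation, the quadratic form converges to that of the same tensor on $B\times\R$. This is negative if $K$ is large.

\smallskip
(ii) From now on $N$ is fixed, and constants may depend on it. The annuli $\{\rho\asymp\rho_0\}$ have uniformly bounded geometry after rescaling. The Jacobi field $\Lie_\xi g-2g$ is bounded by $C\rho^{-3/2}$, so elliptic estimates give the corresponding bounds on all its derivatives. Also $\xi\rho=\rho+O(\rho^{-1/2})$. Hence the rescaled pull-backs of $g$ by the flow of $\xi$ converge smoothly, at the rate $\rho^{-3/2}$, to a Ricci-flat metric with homothety field $\xi$.

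This limit is the tangent cone of $g$ at infinity, so it is a metric cone by \cite{CC}. The invariant Killing field $\xi-r\partial_r$ is normal to the $\cG$-orbits in the link. It therefore descends to a Killing field of the orbit space, a closed interval, and vanishes. The link is a sphere, because $\xi$ is transverse to the level sets of $\rho$.

\smallskip
(iii) Such a Jacobi field $h^*$ is TT, by the maximum principle. Let $E$ be smooth and admissible, with compact support over the principal orbits. By Corollary \ref{perturb}(a), there is $h'\in\XX_0$ with $\cP'(h)h'=E$. Linearising \eqref{down} shows that on $M$ we have $Lh'+\Lie_{U'}g=E$, where $h'=O(r^{-3/2})$ and $\nabla h',U'=O(r^{-5/2})$. Pair with $h^*$ and integrate by parts. The boundary terms are $O(r^{\beta-3/2})$, so $\int\langle E,h^*\rangle=0$. As $E$ is arbitrary, $h^*=0$.
\end{proof}

\section{Expanding solitons with positive Ricci curvature}\label{expander}

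In this section we prove Theorem \ref{soliton}. We use only the statement of Theorem \ref{flat}, and release the notation of Sections \ref{bohm}--\ref{convex}. Write $(M,g_M,\xi)$ for the manifold constructed there, $c_M$ for the constant in (i), and $g_C=dr^2+r^2\gamma$ for its cone. All tensors are $\cG$-invariant.

Fix $\mu\geq\max(1,c_M^{-1})$. Bryant constructed a positively curved, rotationally symmetric, asymptotically conical expanding soliton with $\Hess F=\mu g$ at the origin; see \cite[Appendix A]{Cho}. Its warping function $a$ satisfies $0<a'<1$ and $a''<0$. Since $\Rc(\gamma)=(n-2)\gamma$, the metric
\[
\bar g=dr^2+a(r)^2\gamma
\]
is also an expanding soliton with $\Rc>0$, with the same potential $\bar F$. It has a conical tip, where $\bar g=g_C+O(r^2)$ and $\nabla\bar F=\mu r\partial_r+O(r^3)$.

Fix $\beta\in(1,\frac54)$ such that $-\beta$ is not the real part of an indicial root of $L_{g_C}$. Let $\YY$ be the $C^{0,1/2}$ space with weight $r^{-\beta-2}$ at scale $r$ for $r\leq1$, and weight $r^{-2}$ at unit scale for $r\geq1$. Let $\XX$ be the $C^{2,1/2}$ space with weights $r^{-\beta}$ and $r^{-2}$, with the additional requirement $\nabla_{\nabla\bar F}h\in\YY$. We enlarge $\XX$ by the tensors $(1-\chi(r))a^2k$, where $k$ ranges over a sufficiently large finite sum of TT eigenspaces of $\gamma$. These change the cone at infinity.

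\begin{lemma}\label{bryant}
If $n$ is large, then $L_{\bar F}:\XX\to\YY$ has a bounded right inverse.
\end{lemma}

\begin{proof}
Near the tip the equation can be solved by perturbation from the cone. Near infinity it can be solved using the barrier $r^{-2}$ and the Schauder estimates for Lipschitz drifts \cite{Lun}. After cutting off, we may therefore assume that the source has fixed compact support.

Invariant $1$-forms on the link are exact. So the operator splits into blocks of two kinds. A \emph{TT block} consists of the multiples of one TT eigentensor of $\gamma$. A \emph{scalar block} is spanned by $\phi\,dr^2$, $dr\odot d\phi$, $\phi\gamma$ and $\Hess_\gamma\phi$, where $\Delta_\gamma\phi=-\kappa\phi$.

We claim that on every scalar block
\begin{equation}\label{coercive}
\int\big(|\nabla h|^2-2\Rm(h,h)\big)e^{\bar F}\geq\int a^{-2}|h|^2e^{\bar F}.
\end{equation}
The Lichnerowicz Laplacian of $\gamma$ commutes with $d$ and $\Hess$. So on a level set of $r$, the derivatives along the link and the curvature of $\gamma$ together contribute $(\kappa+O(n))a^{-2}\|h\|^2$. The mixed terms containing the second fundamental form contribute $O(\sqrt{n\kappa})a^{-2}\|h\|^2$. The remaining terms contribute $O(na^{-2}+\sqrt n\,|a''|/a)\|h\|^2$. These constants are absolute. Put $p=(n-1)a'/a+\bar F'$. The soliton equations
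\[
a'\big(a\bar F'+(n-2)a'\big)=n-2+\tfrac12a^2-aa'',\qquad\bar F''=\tfrac12-(n-1)a''/a
\]
give $p\geq(n-2)/a$, $|a''|\leq p$ and $p'\geq-(n-1)/a^2$. By Hardy's inequality, the radial derivative contributes at least $\int(p^2/4+p'/2)|h|^2e^{\bar F}$. Since
\[
\tfrac14p^2+\tfrac12p'-Cna^{-2}-C\sqrt n\,p/a\geq a^{-2}
\]
for large $n$, \eqref{coercive} follows.

Write $\kappa=\nu(\nu+n-2)$, so that $\nu=0$ or $\nu\geq1$. The indicial roots of the block which are larger than $-(n-2)/2$ lie among $\nu-2,\nu,\nu+2$, and they are $0,2$ if $\nu=0$; see \cite{KS}. In particular they exceed $-\beta$. This property and \eqref{coercive} also hold for all but finitely many TT blocks. On the sum of all these blocks, the Lax--Milgram theorem gives a solution. It is $O(r^{-\beta})$ at the tip because of the indicial roots, and $O(r^{-2})$ at infinity by the barrier.

On each remaining TT block the equation has the form $f''+pf'+O(a^{-2})f=E$. We take the solution which vanishes near the tip. It equals $f_\infty+O(r^{-2})$ at infinity, so it belongs to $\XX$.
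\end{proof}

\begin{proof}[Proof of Theorem \ref{soliton}]
\emph{Step 1: gluing.} Let $\ep>0$ be small. Rescale the chart of $M$ so that $\ep^2g_M=g_C+O((\ep/r)^{3/2})$ for $r\geq\ep$, and extend $r$ so that $r\asymp\ep$ on the remaining compact part. Put
\begin{align*}
g_\ep&=g_C+\chi(r)(\ep^2g_M-g_C)+(1-\chi(r/\ep))(\bar g-g_C),\\
X_\ep&=\mu\xi+(1-\chi(r/\ep))(\nabla\bar F-\mu r\partial_r),
\end{align*}
extended by $\ep^2g_M$ and $\mu\xi$. We look for $g=g_\ep+h$ with
\begin{equation}\label{soleq}
-2\Rc(g)+\Lie_Xg-g=0,\qquad X=X_\ep+W,
\end{equation}
where $W$ is the DeTurck field of $g$ with respect to $g_\ep$. For $h=0$ the left side is $O((\ep/r)^{3/2})$ and is supported in $\{r\leq2\}$. So its norm in $\YY$ is $O(\ep^{3/2})$.

By Theorem \ref{flat}(iii) and \cite{LM}, $L_{g_M}$ has a right inverse on tensors with weight $r^{-\beta}$. Patch it with the inverse of Lemma \ref{bryant}, using cut-off functions of $\log r/\log\ep$ with transitions in $\{\ep^{2/3}\leq r\leq\ep^{1/3}\}$. The error is $O(1/|\log\ep|)$, so the linearisation of \eqref{soleq} has a uniformly bounded right inverse. The quadratic terms are bounded by $C\ep^{-\beta}\|h\|_\XX^2$. As $\beta<3/2$, the contraction principle gives a solution with $\|h\|_\XX\leq C\ep^{3/2}$.

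In particular $\ep^{-2}g\to g_M$ smoothly on compact subsets of $M$, and $g\to\bar g$ smoothly on compact subsets of $\{r>0\}$.

\smallskip
\emph{Step 2: the Ricci curvature near the tip.} Fix a small $r_0>0$. On $\{r\leq r_0\}$ we have $r^2|\Rc(g)|\leq Cr_0^2+o(1)$. The Bianchi identity gives $\Delta X+\Rc(X)=0$, so
\[
\Delta W+\Rc(W)=-(\dv-\tfrac12d\tr)\Lie_{X_\ep}g=O(\ep^{3/2}r^{-\beta-1}).
\]
For the estimate we used that the middle expression vanishes for both $(\ep^2g_M,\mu\xi)$ and $(\bar g,\nabla\bar F)$.

A Poisson equation on $M$ gives $v\asymp r^{1-\beta}$ with $\Delta v\leq-cr^{-1-\beta}$. This is a barrier on $\{r\leq r_0\}$, and $W=O(\ep^{3/2})$ on the boundary. Hence $|W|\leq C\ep^{3/2}r^{1-\beta}$, and $|\nabla W|\leq C\ep^{3/2-\beta}=o(1)$. Now \eqref{soleq} and Theorem \ref{flat}(i) give
\[
\Rc(g)=\tfrac12\Lie_Xg-\tfrac12g\geq\big(\mu c_M-\tfrac12-Cr_0^2-o(1)\big)g>0\quad\text{on }\{r\leq r_0\}.
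\]
On compact subsets of $\{r\geq r_0\}$, positivity follows from $\Rc(\bar g)>0$.

\smallskip
\emph{Step 3: the Ricci curvature near infinity.} Reparametrise the end so that $\nabla\bar F=\frac12r\partial_r$ and $\bar g$ is asymptotic to a cone with radial function $r$. Then $g=g_\infty+O(r^{-2})$ in $C^2$ at unit scale, where $g_\infty=dr^2+r^2\gamma_\ep$. Let $\tilde g(t)$ be $t$ times the pull-back of $g$ by $r\mapsto r/\sqrt t$. It solves the Ricci--DeTurck flow whose background is the flow of $\bar g$.

On $\{\frac12\leq r\leq2\}$, the metrics $\tilde g(t)$ are bounded in $C^2$ and attain the smooth initial value $g_\infty$. By parabolic regularity they are smooth up to $t=0$, uniformly in $\ep$. So $g$ is asymptotically conical with all derivatives.

The tensor $\Rc(g_\infty)$ annihilates $\partial_r$ and is uniformly positive along the link. At $t=0$,
\[
\partial_t\Rc(\partial_r,\partial_r)=(\Delta\Rc)(\partial_r,\partial_r)=2r^{-2}\Sc(g_\infty)\geq c>0,
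\]
and the mixed components of $\Rc(\tilde g(t))$ are $O(t)$. Therefore $\Rc(\tilde g(t))\geq ct\,\tilde g(t)$ on $\{r=1\}$ for $t\leq t_0$, with $t_0$ independent of $\ep$. Together with Step 2, this shows that for small fixed $\ep$,
\begin{equation}\label{riclower}
\Rc(g)\geq c\,(1+r)^{-4}g\quad\text{on }M .
\end{equation}

\smallskip
\emph{Step 4: the soliton is gradient and unstable.} We use an integral identity; compare the treatment of the gradient condition in \cite{BC}. Let $\omega=dX^\flat$, $F=\Sc+|X|^2$ and $\Xi=X^\flat-dF$. From \eqref{soleq} and $\Delta X+\Rc(X)=0$ we get $d^*\omega=\iota_X\omega-\Xi$.

Applying $d$ gives $(\Delta+\nabla_X)|\omega|\geq-Cr^{-2}|\omega|$ near infinity, where $\omega=O(r^{-2})$. By the maximum principle $|\omega|\leq Ce^{-r^2/5}$, and $\nabla\omega$ obeys the same bound up to a power of $r$. Since $F=r^2/4+O(1)$, we may integrate by parts:
\[
\int|\omega|^2e^F=\int\langle\Xi,d^*\omega-\iota_{\nabla F}\omega\rangle e^F=-\int|\Xi|^2e^F .
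\]
So $X=\nabla F$.

Finally, consider the tensor of Theorem \ref{flat}(iv). On its support $\ep^{-2}g\to g_M$, and the oscillation of $F$ tends to zero. So $\int(|\nabla h|^2-2\Rm(h,h))e^F<0$ for small $\ep$. The spectrum of $L_F$ is discrete, and hence $L_F$ has a positive eigenvalue with an invariant eigentensor.
\end{proof}

\section{Non-uniqueness of solutions coming out of a cone}\label{flows}

Let $(M,g,F)$ be the soliton just constructed. Let $\Lambda>0$ be the largest eigenvalue of $L_F$ on invariant tensors, and $\psi$ an eigentensor. As in \cite{DOS}, we consider solutions $g_s=g+h_s$ of the rescaled Ricci--DeTurck flow
\begin{equation}\label{rescaled}
\partial_sg_s=-2\Rc(g_s)+\Lie_{\nabla F+W}\,g_s-g_s,
\end{equation}
where $W$ is the DeTurck field with respect to $g$. In terms of $h$ this reads
\[
\partial_sh=g_s^{pq}\nabla_p\nabla_qh+\nabla_{\nabla F}h+\Rm*h+\nabla h*\nabla h,
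\]
and its linearisation at $h=0$ is $L_F$.

\begin{lemma}\label{ancient}
There is an invariant solution of \eqref{rescaled} on some interval $(-\infty,s_0]$ with
\[
|\nabla^jh_s|\leq C_je^{\Lambda s}e^{-2F/3},\qquad e^{-\Lambda s}h_s\to\psi\ \text{ as }s\to-\infty .
\]
There is no $s_1$ such that $g_s$ is a normalised expanding gradient soliton for all $s\leq s_1$.
\end{lemma}

\begin{proof}
Insert $\sum_{j=1}^Je^{j\Lambda s}\psi_j$, with $\psi_1=\psi$, into the equation. For $j\geq2$ we must solve $(j\Lambda-L_F)\psi_j=Q_j$, where $Q_j$ is at least quadratic in the earlier terms and their derivatives. As $j\Lambda$ lies above the spectrum, this can be done in $L^2(e^F)$. Local estimates show inductively that all derivatives of $\psi_j$ are $O(e^{-F/3})$, so that $Q_{j+1}\in L^2(e^F)$. The sum solves the equation up to $O(e^{(J+1)\Lambda s})$.

Start the exact flow from this sum at a very negative time. While the difference $d$ between the two remains small, the maximum principle gives
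\[
\tfrac d{ds}\sup|d|\leq C_0\sup|d|+Ce^{(J+1)\Lambda s},
\]
with $C_0$ independent of $J$. Choose $(J+1)\Lambda>C_0$. Then $|d|\leq Ce^{(J+1)\Lambda s}$ up to a fixed time $s_0$. Letting the starting time tend to $-\infty$ gives a solution $h_s=e^{\Lambda s}\psi+O(e^{2\Lambda s})$.

Since $h$ is small, the function $v=|h|^{11/10}$ satisfies
\[
(\partial_s-g_s^{pq}\nabla_p\nabla_q-\nabla_{\nabla F})v\leq Cr^{-2}v .
\]
Outside a compact set, $e^{11\Lambda s/10}e^{-9F/10}$ and $e^{\Lambda s}$ are supersolutions. Compare $v$ with a large multiple of the first plus an arbitrarily small multiple of the second. This gives $|h_s|\leq Ce^{\Lambda s}e^{-9F/11}$, and interpolation bounds the derivatives.

Suppose that $g_s$ is a normalised soliton for all $s\leq s_1$. By \eqref{riclower}, its Ricci curvature is positive for very negative $s$. So its soliton field is $-\frac12\Rc(g_s)^{-1}d\,\Sc(g_s)$, and the same formula for $g$ gives $\nabla F$. Then \eqref{rescaled} becomes $\partial_sg_s=\Lie_{Y_s}g_s$, where by \eqref{riclower} $Y_s$ and its derivatives are $O(e^{\Lambda s}e^{-3F/5})$. In the limit, $\Lambda\psi=\Lie_Yg$ with $Y=O(e^{-3F/5})$.

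On the other hand, put $\dv_F=e^{-F}\dv e^F$. Then $\dv_FL_F=(\Delta+\nabla_{\nabla F}-\frac12)\dv_F$, so $\dv_F\psi=0$. Therefore $\Lambda\int|\psi|^2e^F=\int\langle\psi,\Lie_Yg\rangle e^F=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
First let $n=4m+4$. By \eqref{riclower} and Lemma \ref{ancient}, we may decrease $s_0$ so that $\Rc(g_s)>0$ for $s\leq s_0$. The $g_s$ have uniformly bounded geometry. Pulling back $t\,g_{\log t}$ by the diffeomorphisms generated by $-t^{-1}(\nabla F+W)$ gives a complete Ricci flow $g(t)$, $t\in(0,e^{s_0}]$, with the stated bounds. These diffeomorphisms fix the origin. Since $g_s\to g$ uniformly, the flow converges as $t\searrow0$, in the pointed Gromov--Hausdorff sense, to the asymptotic cone $X$ of $g$. So it comes out of $X$.

As $X$ is a cone, each of the flows
\[
g^\kappa(t)=\kappa^{-1}g(\kappa t),\qquad0<\kappa\leq e^{s_0},\quad t\in(0,1],
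\]
comes out of $X$ with the same bounds. By Lemma \ref{ancient}, none of them is isometric to the soliton on an interval $(0,T)$.

Suppose that two of them are isometric on some $(0,T)$. Then there is $c>0$ such that, for all very negative $s$, the metric $g_s$ is isometric to $g_{s-jc}$ for every $j\in\mathbb N$. The isometries preserve the sets where the scalar curvature is maximal, and these lie in a fixed compact set. Letting $j\to\infty$ shows that $g_s$ is isometric to $g$. This contradicts Lemma \ref{ancient}.

Every other large $n$ has the form $4m+4+j$ with $j\in\{2,3,5\}$. Take the product of the flows above with a positively curved, rotationally symmetric expanding soliton on $\R^j$. The same argument applies, because the factors of a normalised gradient soliton which is a Riemannian product are normalised gradient solitons.
\end{proof}

\end{document}
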